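# Sharp eigenvalue ratios on convex domains and under CD(0,∞)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Neumann eigenvalues of every bounded convex domain satisfy $\lambda_k\le k^2\lambda_1$ for all $k$. This sharp inequality was conjectured, and was known only for $k\le3$. The proof uses only the condition $CD(0,\infty)$. Under the same condition we prove $\lambda_{k+1}\le4\lambda_k$, which settles a conjecture of Funano with the optimal constant, and $\lambda_l\le C(l/k)^2\lambda_k$ for $l\ge k$ with an absolute constant $C$. As a consequence, the higher-order Buser inequality holds with a constant independent of both the order and the dimension.

## 1. Introduction

Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the Neumann eigenvalues of a bounded convex domain in $\mathbb R^n$. On an interval, $\lambda_k=k^2\lambda_1$. The conjecture that $\lambda_k\le k^2\lambda_1$ on every convex domain is recorded in [AIM, Conjecture 3.2], in an entry attributed to Henrot. The case $k=2$ goes back to Ashbaugh and Benguria [AB93], [A, Problem 10]. See [TZ, §1] for the history.

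The best previous results are the following.

* Tang and Zhang [TZ] proved the conjecture for $k=2$ and $k=3$ in 2026.
* For general $k$, Liu [L] proved $\lambda_k\le\big(\frac{16e}{e-1}\big)^2k^2\lambda_1\approx641\,k^2\lambda_1$ under nonnegative Bakry–Émery curvature.
* Funano [F1] conjectured that $\lambda_{k+1}\le C\lambda_k$, with $C$ absolute, on compact weighted Alexandrov spaces satisfying $CD(0,\infty)$. For convex domains in $\mathbb R^n$ he proved $\lambda_{k+1}\le Cn^4\lambda_k$ [F2] and $\lambda_l\le Cn^{10}(l/k)^2\lambda_k$ for $l\ge k$ [F3].

**Setting.** Throughout, $(X,d,\mu)$ is an $RCD(0,\infty)$ probability space, not a point, whose Laplacian $L$ has discrete spectrum and bounded eigenfunctions. The eigenvalues of $-L$ are $0=\lambda_0<\lambda_1\le\cdots$. This includes:

* bounded convex domains, with the Neumann condition;
* compact connected weighted manifolds $(M,e^{-V}d\mathrm{vol})$ with $\mathrm{Ric}+\nabla^2V\ge0$ and empty or convex boundary;
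* the Alexandrov spaces in Funano's conjecture.

**Theorem 1.** For every $k\ge1$, $\ \lambda_k\le k^2\lambda_1$.

Equality holds for the box $(0,\pi)\times(0,\pi/k)^{n-1}$, so the constant is optimal for every $k$ in every dimension.

**Theorem 2.** If $\lambda>0$ is an eigenvalue, then $[\frac43\lambda,4\lambda]$ contains an eigenvalue. In particular $\lambda_{k+1}\le4\lambda_k$ for every $k\ge1$.

**Theorem 3.** There is an absolute constant $C$ such that $\lambda_l\le C(l/k)^2\lambda_k$ for all $l\ge k\ge1$.

The interval shows that $4$ is the best constant valid for all $k$ in Theorem 2, and that Theorem 3 is optimal up to the value of $C$.

For the corollary, let $h_k=\inf\max_i\mu^+(S_i)/\mu(S_i)$. The infimum is over disjoint Borel sets $S_0,\dots,S_k$ of positive measure, and $\mu^+$ is the Minkowski boundary measure.

**Corollary 4.** On a closed weighted manifold with $\mathrm{Ric}+\nabla^2V\ge0$,
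$$C^{-1}\sqrt{\lambda_k}\le h_k\le C\sqrt{\lambda_k\log(1+k)}\qquad(k\ge1),$$
with $C$ absolute.

Liu [L, §4.1] proved $h_k\ge\sqrt{\lambda_k}/(57k)$ and left the optimal order in $k$ open.

**Method.** Our method resembles the one by which Bogachev, Shaposhnikov and Wang [BSW], following Cinti–Otto and Ledoux, prove dimension-free Sobolev–Kantorovich inequalities. Curvature enters only through pointwise bounds for the heat semigroup. These bounds are applied one level set at a time, with a weight tuned so that the error terms can be absorbed.

For Theorem 1, write $(f,|\nabla f|)=r(\cos\theta,\sin\theta)$ for a first eigenfunction $f$, scaled so that $\lambda_1=1$. We localize the semigroup gradient bound to the level sets of $\theta$ with weight $r^p$, and tune $p$ to equal the spectral parameter. This yields a closed one-dimensional system. We analyse it by a Prüfer angle, as Ashbaugh and Benguria [AB89] did for Schrödinger operators on an interval, using a new nonlinear barrier.

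For Theorem 3 we use, as in [BSW], pointwise domination by $P_t(f^2)$, a splitting into low and high frequencies, and dyadic summation. We apply these to the spectral embedding of Lee, Oveis Gharan and Trevisan [LOT].

## 2. Preliminaries

Let $P_t=e^{tL}$. We use the chain and Leibniz rules for $\nabla$ and $L$, and two standard consequences of the curvature condition ([BGL] in the smooth case, [AGS] and [S] in general):
$$|\nabla P_th|\le P_t|\nabla h|,\qquad (P_th)^2+2t|\nabla P_th|^2\le P_t(h^2).\tag{2.1}$$
Integrals over $X$ are with respect to $\mu$. By rescaling the metric we may normalize any positive eigenvalue to be $1$.

**Lemma 5.** Let $Lf=-f$ and $g=|\nabla f|$. Then $g\in W^{1,2}\cap L^\infty$, and for $H\in W^{1,2}$,
$$\int\nabla f\cdot\nabla H=\int fH,\qquad\text{and}\qquad\int\nabla g\cdot\nabla H\le\int gH\quad\text{if }H\ge0.\tag{2.2}$$

*Proof.* By (2.1), $g$ is bounded and $P_tg\ge e^{-t}g$. Hence $t^{-1}\int(g-P_tg)H\le\int gH$ for $H\ge0$. Taking $H=g$ shows that $g\in W^{1,2}$. Now let $t\to0$. ∎

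## 3. Reduction to one dimension

Let $Lf=-f$, $f\ne0$, and $g=|\nabla f|$. Write $f=r\cos\theta$ and $g=r\sin\theta$, with $r\ge0$ and $\theta\in[0,\pi]$. Fix $p>2$. In Sections 3–5 we abbreviate
$$s=\sin\theta,\qquad c=\cos\theta,\qquad\kappa=ps-1/s.$$

On $X_+=\{g>0\}$ define the vector fields
$$N=\frac{c\nabla g-s\nabla f}{r},\qquad Z=\frac{c\nabla f+s\nabla g}{g}.$$
Then
$$\nabla f=rs(cZ-N),\qquad\nabla g=r(s^2Z+cN),\qquad|cZ-N|=1,\tag{3.1}$$
and both $r|N|$ and $r|Z|$ are at most $r+|\nabla g|$. For $\alpha>1$ and $\phi\in C^1[0,\pi]$, the function $r^\alpha\phi(\theta)$ is a $C^1$ function of $(f,g)$, and
$$\nabla\big(r^\alpha\phi(\theta)\big)=r^\alpha(\phi'N+\alpha s\phi Z)\quad\text{on }X_+.\tag{3.2}$$
This gradient vanishes a.e. off $X_+$, because $\nabla f$ and $\nabla g$ do.

Let $A,B,F,D$ be the images under $\theta:X_+\to(0,\pi)$ of the finite measures
$$r^p|N|^2\mu,\qquad r^p(N\cdot Z)\mu,\qquad r^p|Z|^2\mu,\qquad r^p\mu.$$
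The matrix-valued measure $\begin{pmatrix}A&B\\B&F\end{pmatrix}$ is positive semidefinite. By (3.1),
$$D=A-2cB+c^2F.\qquad\text{We also set}\qquad I=A-cB.\tag{3.3}$$
For $U_\phi=r^{p/2}\phi(\theta)$, formula (3.2) gives
$$\int|\nabla U_\phi|^2-p\int_{X_+}U_\phi^2=Q(\phi):=\int\Big[\phi'^2A+ps\,\phi\phi'B+\phi^2\Big(\frac{p^2s^2}4F-pD\Big)\Big].\tag{3.4}$$

**Lemma 6.** There is a Radon measure $\Sigma\ge0$ on $(0,\pi)$ such that, in distributions,
$$A'=(p-2)sB+c\Sigma,\qquad B'=\frac csB+\kappa F+\Sigma.\tag{3.5}$$
In particular $A$ and $B$ have densities of locally bounded variation. Moreover $I\ge0$, and $D$ has full support.

*Proof.* Use $H=r^{p-1}\tau(\theta)$, with $\tau\in C_c^\infty(0,\pi)$, in (2.2). By (3.1) and (3.2), the measures $V_1=sI$ and $V_2=cA+s^2B$ satisfy
$$V_1'=cD-(p-1)s^2(cF-B),\qquad V_2'=\Sigma-sD+(p-1)s(s^2F+cB),$$
where $\Sigma$ is a nonnegative distribution, hence a Radon measure. Since $A=sV_1+cV_2$ and $sB=sV_2-cV_1$,
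$$A'+sB=sV_1'+cV_2'=(p-1)sB+c\Sigma,$$
$$(sB)'-A=sV_2'-cV_1'=-D+(p-1)s^2F+s\Sigma.$$
Together with (3.3) this gives (3.5).

From (3.5) we get
$$I'=\kappa(B-cF),\qquad\text{so}\qquad cI'=\kappa(I-D).\tag{3.6}$$
On $(0,\pi/2)$ put $J=sc^{p-1}I$. Then
$$J'=c^{p-2}(1-ps^2)D,$$
so $J$ is first nondecreasing and then nonincreasing. Its limit at $\pi/2$ is $0$ because $I$ is locally bounded. Its limit at $0$ is $0$ because $I$ is integrable and $1/s$ is not. Hence $I\ge0$ on $(0,\pi/2)$. Replacing $f$ by $-f$ gives the other half.

Suppose $D$ vanishes near some $\theta_0$. By symmetry we may assume $\theta_0<\pi/2$. This property does not depend on $p$, so we may also assume $p\sin^2\theta_0>1$. Since $A,B\ll D$, we have $J=0$ near $\theta_0$. As $J(\pi/2-)=0$, the formula for $J'$ forces $D((\theta_0,\pi/2))=0$. Thus $g\le f\tan\theta_0$ a.e. on $\{f>0\}$. Taking $H=f_+/(f_++t)$ in (2.2) gives
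$$\int\frac{f_+^2}{f_++t}=\int_{\{f>0\}}\frac{t\,g^2}{(f+t)^2}\le t\tan^2\theta_0.$$
Letting $t\to0$ yields $f_+=0$. This is impossible, since $\int f=0$ and $f\neq0$. ∎

## 4. The one-dimensional comparison

**Proposition 7.** Let $k\ge2$ be an integer, $\omega>k$ and $p=\omega^2$. Let $\varepsilon\in(0,\pi/2)$ be so small that
$$\omega\sin\varepsilon<1,\qquad\omega\varepsilon+\arcsin(\omega\sin\varepsilon)\le(\omega-k)\pi/2.\tag{4.1}$$
Let $A,B,F,\Sigma$ be smooth functions on $K=[\varepsilon,\pi-\varepsilon]$ satisfying (3.5). Define $D$, $I$ and $Q$ by (3.3) and (3.4), integrating over $K$. Assume that
$$A>0,\qquad I>0,\qquad AF\ge B^2,\qquad\Sigma\ge0.$$
Then $Q\le0$ on a $(k+1)$-dimensional subspace of $H^1(K)$.

*Proof.* **Step 1: the Prüfer equation.** Set
$$\eta=\frac B{sA},\qquad a=\frac IA=1-sc\,\eta>0,\qquad\nu=\frac{F-B^2/A}{I}\ge0,\qquad\ell=-\frac{\log a}{sc}.$$
The function $\ell$ extends continuously to $\pi/2$, with value $\ell_*=\eta(\pi/2)$. By (3.3), (3.5) and (3.6),
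$$D=I(a+c^2\nu),\qquad\frac{I'}I=\kappa(s\eta-c\nu),\qquad\frac{A'}A=(p-2)s^2\eta+\frac{c\Sigma}A.\tag{4.2}$$
Since $(sc\,\ell)'=A'/A-I'/I$, we obtain, for $\theta\ne\pi/2$,
$$\ell'=\frac{\cos2\theta}{sc}(\eta-\ell)+\frac{\Sigma}{sA}+\frac{\kappa\nu}s.\tag{4.3}$$

The Euler–Lagrange equation of $Q$ is
$$M=A\phi'+\tfrac p2sB\phi,\qquad M'=\tfrac p2sB\phi'+\big(\tfrac{p^2}4s^2F-pD\big)\phi.$$
Let $\phi$ be the solution with $\phi(\varepsilon)=1$ and $M(\varepsilon)=0$. The integrand of $Q(\phi)$ equals $(\phi M)'$. Away from the isolated zeros of $\phi$,
$$(M/\phi)'=\tfrac{p^2}4s^2F-pD-\big(M/\phi-\tfrac p2sB\big)^2/A.$$
By (4.2), the function $Y=M/(I\phi)$ therefore satisfies
$$Y'=-a(Y^2+p)+\eta Y+\nu\big(\tfrac{p^2}4s^2-pc^2+\kappa cY\big).$$
Define $\psi$ continuously by $\phi=\rho\cos\psi$ and $M=-\omega I\rho\sin\psi$, with $\rho>0$ and $\psi(\varepsilon)=0$. Then $Y=-\omega\tan\psi$, so on all of $K$,
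$$\psi'=R(\theta,\psi):=\omega a+\eta\sin\psi\cos\psi+\nu\Big[\omega\Big(c^2-\frac{ps^2}4\Big)\cos^2\psi+\kappa c\sin\psi\cos\psi\Big].\tag{4.4}$$
We shall prove that $\psi(\pi-\varepsilon)\ge k\pi$.

**Step 2: the barrier.** Put
$$\gamma(\theta,y)=\frac{ps^2-\sin^2y}{2\omega}.$$
For fixed $\theta$, let $(\Phi^\theta_t)_{t\in\mathbb R}$ be the flow of $dy/dt=-\gamma(\theta,y)$ on $\mathbb R$. For $\theta\in[\varepsilon,\pi/2]$ define
$$\beta=\Phi^\varepsilon_{-\ell(\varepsilon)}(0),\qquad\Psi(\theta,t)=\Phi_t^\theta\big(\beta+\omega(\theta-\varepsilon)\big),\qquad\bar\psi(\theta)=\Psi(\theta,\ell(\theta)).$$
Thus $\bar\psi(\varepsilon)=0$. Write $\mathsf S=\sin\Psi$, $\mathsf C=\cos\Psi$ and $\gamma=\gamma(\theta,\Psi)$.

We claim that $\gamma\ge0$ for all $(\theta,t)$. The points $\pm\arcsin(\omega\sin\varepsilon)$ are fixed by $\Phi^\varepsilon$, so $|\beta|<\arcsin(\omega\sin\varepsilon)$. While $\omega s<1$ we have $\frac d{d\theta}\arcsin(\omega s)\ge\omega$, and hence $|\Psi(\theta,0)|\le\arcsin(\omega s)$. This gives $\gamma\ge0$ at $t=0$, the case $\omega s\ge1$ being trivial. Since $\partial_t\gamma=\gamma\,\mathsf S\mathsf C/\omega$, the claim follows.

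By (4.3) and (4.4), on $[\varepsilon,\pi/2)$,
$$R(\theta,\bar\psi)-\bar\psi'=E+\nu G+\frac{\gamma\Sigma}{sA},\tag{4.5}$$
where the following functions of $(\theta,t)$ are evaluated at $t=\ell(\theta)$:
$$G=\omega\Big(c^2-\frac{ps^2}4\Big)\mathsf C^2+\kappa c\,\mathsf S\mathsf C+\frac{\kappa\gamma}s,$$
$$E=\omega a+\eta\,\mathsf S\mathsf C-\partial_\theta\Psi+\gamma\frac{\cos2\theta}{sc}(\eta-t).$$
In $E$, we regard $a=e^{-sct}$ and $\eta=(1-a)/(sc)$ as functions of $(\theta,t)$.

**Step 3: $G\ge0$ and $E\ge0$.** Since $2\omega\gamma=\kappa s\,\mathsf S^2+ps^2\mathsf C^2$,
$$2\omega G=(\kappa\mathsf S+\omega c\,\mathsf C)^2+p\Big(\frac p2-1\Big)s^2\mathsf C^2\ge0.$$

Next, $E(\theta,0)=\omega-\omega=0$. To differentiate $E$ in $t$, use the formula for $\partial_t\gamma$ above together with
$$\partial_ta=-sc\,a,\qquad\partial_t\eta=a=1-sc\,\eta,$$
$$\partial_t(\mathsf S\mathsf C)=-\gamma(1-2\mathsf S^2),\qquad\partial_t\partial_\theta\Psi=-\omega sc+\frac{\mathsf S\mathsf C}\omega\partial_\theta\Psi.$$
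This gives
$$\begin{aligned}\partial_tE-\frac{\mathsf S\mathsf C}\omega E&=\omega sc(1-a)-\eta\gamma(1-2\mathsf S^2+\cos2\theta)-\frac{\eta\,\mathsf S^2\mathsf C^2}\omega\\&=\frac\eta\omega\Big[ps^2c^2-(ps^2-\mathsf S^2)(c^2-\mathsf S^2)-\mathsf S^2\mathsf C^2\Big]\\&=\frac{p-1}\omega\,s^2\mathsf S^2\,\eta.\end{aligned}$$
The function $\eta$ has the sign of $t$. So $E\exp\big(-\int_0^t\mathsf S\mathsf C/\omega\big)$ is minimal at $t=0$, and $E\ge0$ for all $t\in\mathbb R$.

**Step 4: matching at $\pi/2$.** By (4.5), $\bar\psi$ is a subsolution of (4.4). Hence $\psi\ge\bar\psi$ on $[\varepsilon,\pi/2]$. By (4.1), $\Psi(\pi/2,0)\ge k\pi/2$. The maps $\Phi_t^\theta$ are increasing, so
$$\psi(\pi/2)\ge\Phi^{\pi/2}_{\ell_*}(k\pi/2).$$

The hypotheses are invariant under the reflection $\theta\mapsto\pi-\theta$, $B\mapsto-B$, which changes the sign of $\ell_*$. So the Prüfer angle $\tilde\psi$ of the reflected data satisfies
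$$\tilde\psi(\pi/2)\ge\Phi^{\pi/2}_{-\ell_*}(k\pi/2)=k\pi-\Phi^{\pi/2}_{\ell_*}(k\pi/2).$$
The equality holds because $\gamma(\theta,k\pi-y)=\gamma(\theta,y)$.

The function $k\pi-\tilde\psi(\pi-\theta)$ solves (4.4), equals $k\pi$ at $\pi-\varepsilon$, and is at most $\psi$ at $\pi/2$. Solutions cannot cross, so $\psi(\pi-\varepsilon)\ge k\pi$.

**Step 5: test functions.** It follows that $\phi$ has at least $k$ interior zeros. Cut $\phi$ at its zeros and extend each piece by $0$. The integrand of $Q$ is $(\phi M)'$ and $M(\varepsilon)=0$, so every piece ending at a zero has $Q=0$.

If there are at least $k+1$ such pieces, we are done. Otherwise $\psi(\pi-\varepsilon)\in[k\pi,k\pi+\pi/2)$, and the last piece has $Q=(\phi M)(\pi-\varepsilon)\le0$. In both cases we have $k+1$ nonzero functions with $Q\le0$, supported on non-overlapping intervals. ∎

## 5. Proof of Theorem 1

It remains to pass from smooth coefficients to the measures of Section 3. Normalize $\lambda_1=1$ and suppose that $\lambda_k>k^2$ for some $k\ge2$. Fix $p=\omega^2\in(k^2,\lambda_k)$, and apply Section 3 to a first eigenfunction.

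Let $\mathcal V$ be the set of $\phi\in C[0,\pi]$ for which $U_\phi$ is orthogonal to the eigenfunctions of index $0,\dots,k-1$. It is a closed subspace of codimension at most $k$. Let $\mathcal H_\varepsilon\cong H^1(K)$ be the space of $H^1$ functions on $[0,\pi]$ that are constant on $[0,\varepsilon]$ and on $[\pi-\varepsilon,\pi]$. By (3.4),
$$Q(\phi)\ge(\lambda_k-p)\int\phi^2\,dD\qquad(\phi\in\mathcal V\cap\mathcal H_\varepsilon).\tag{5.1}$$
This holds first for $C^1$ functions, and then by density, since $A$ and $B$ are bounded on $K$.

**A strictly positive perturbation.** For $\tau>0$ put
$$F^0=\tau s^2,\quad\Sigma^0=0,\quad B^0=\tau s\int_0^\theta(p\sin^2x-1)\,dx,\quad A^0=1+(p-2)\int_0^\theta B^0(x)\sin x\,dx.$$
These functions solve (3.5). Fix $\tau$ so small that $A^0\ge\frac12$, $I^0>0$ and $A^0F^0>(B^0)^2$ on $(0,\pi)$. The associated form satisfies $Q^0(\phi)\ge\frac14\|\phi'\|_2^2-C_1\|\phi\|_\infty^2$ for some $C_1>0$.

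Since $D$ has full support and $H^1(0,\pi)$ embeds compactly in $C[0,\pi]$, there is $C_2>0$ such that
$$(C_1+1)\|\phi\|_\infty^2\le\tfrac14\|\phi'\|_2^2+C_2\int\phi^2\,dD\qquad(\phi\in H^1).$$
Indeed, otherwise a normalized sequence would converge uniformly to a nonzero function vanishing $D$-a.e. With $\delta=(\lambda_k-p)/C_2$, inequality (5.1) now gives
$$(Q+\delta Q^0)(\phi)\ge\delta\|\phi\|_\infty^2\qquad(\phi\in\mathcal V\cap\mathcal H_\varepsilon)$$
for every $\varepsilon$.

Let $Q_K$ be the part of $Q+\delta Q^0$ coming from $K$. Outside $K$ we have $\phi'=0$, and the coefficients are finite measures on $(0,\pi)$. So we may fix $\varepsilon$ so small that (4.1) holds, $F$ has no atom on $\partial K$, and
$$Q_K(\phi)\ge\tfrac\delta2\|\phi\|_\infty^2\qquad(\phi\in\mathcal V\cap\mathcal H_\varepsilon).\tag{5.2}$$

**Smoothing.** Let $\varrho_j$ be standard mollifiers. The convolutions of $A,B,F,\Sigma$ with $\varrho_j$ satisfy (3.5) on $K$ up to errors of the form $(b\sigma)*\varrho_j-b(\sigma*\varrho_j)$, with $b$ smooth and $\sigma$ a Radon measure. These errors tend to $0$ in $L^1(K)$.

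Put $F_j=F*\varrho_j$ and $\Sigma_j=\Sigma*\varrho_j$. Let $(A_j,B_j)$ solve (3.5) exactly with these data, starting from the values of $A*\varrho_j$ and $B*\varrho_j$ at $\varepsilon$. By Gronwall's lemma, $A_j-A*\varrho_j$ and $B_j-B*\varrho_j$ tend to $0$ uniformly on $K$. So does $A_j-cB_j-I*\varrho_j$, because $B$ is locally bounded.

Convolution preserves positive semidefiniteness and the inequality $I\ge0$. The corresponding inequalities for the perturbation are strict, uniformly on $K$. Hence, for large $j$,
$$(A_j,B_j,F_j,\Sigma_j)+\delta(A^0,B^0,F^0,0)$$
satisfies the hypotheses of Proposition 7, and its first entry is at least $\delta/4$. Let $Q_j$ be its form. By counting dimensions, there is $\phi_j\in\mathcal V\cap\mathcal H_\varepsilon$ with $\|\phi_j\|_\infty=1$ and $Q_j(\phi_j)\le0$.

On $K$ we have $A_j\to A$ and $B_j\to B$ boundedly a.e., and $F_j\to F$ weakly as measures. Therefore $(\phi_j)$ is bounded in $H^1$. A subsequence converges uniformly, and weakly in $H^1$, to some $\phi\in\mathcal V\cap\mathcal H_\varepsilon$ with $\|\phi\|_\infty=1$. The leading term of the form is lower semicontinuous along this sequence, and the other terms converge. So $Q_K(\phi)\le0$, contradicting (5.2). ∎

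## 6. Proof of Theorem 2

Tang and Zhang [TZ] used the square of an eigenfunction and the inequality in (6.1) to prove $\lambda_2\le4\lambda_1$. A third spectral moment lets us treat every eigenvalue.

Let $Lf=-f$, $u=f^2$ and $v=g^2=|\nabla f|^2$. Normalize $\int u^2=1$ and put $b=\int v^2$. Taking $H=f^3$ and $H=g^3$ in the two parts of (2.2) gives
$$\int uv=\frac13,\qquad\int|\nabla v|^2\le\frac43b.\tag{6.1}$$
Let $u_i$ be the coefficients of $u$ in an orthonormal eigenbasis, and let $m_j=\sum_i\lambda_i^ju_i^2$. Since $-Lu=2(u-v)\in W^{1,2}$, we have $\int\nabla u\cdot\nabla v=\frac23-2b$, and
$$m_1=\frac43,\qquad m_2=\frac43+4b,\qquad m_3=4\int|\nabla(u-v)|^2=16b+4\int|\nabla v|^2\le\frac{64}3b.$$
Therefore
$$\sum_i\lambda_i(3\lambda_i-4)(\lambda_i-4)\,u_i^2=3m_3-16m_2+16m_1\le0.$$
If no eigenvalue lay in $[\frac43,4]$, this sum would be positive, because $m_1>0$. ∎

## 7. Proof of Theorem 3

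In this section $C$ denotes absolute constants, and norms of vectors and of their gradients are Euclidean (Hilbert–Schmidt). Let $\mathcal N(\Lambda)=\#\{j\ge0:\lambda_j<\Lambda\}$.

**Proposition 8.** There is an absolute constant $C_0$ such that, if $\Lambda\ge C_0^2\lambda>0$, the number $m$ of eigenvalues in $(\lambda/4,\lambda]$ satisfies $m\le C\sqrt{\lambda/\Lambda}\;\mathcal N(\Lambda)$.

This implies Theorem 3. Indeed, we may assume $\lambda_l\ge C_0^2\lambda_k$. Take $\Lambda=\lambda_l$, so that $\mathcal N(\Lambda)\le l$, and sum over $\lambda=4^{-j}\lambda_k$, $j\ge0$. The result is $k\le2Cl\sqrt{\lambda_k/\lambda_l}$.

*Proof.* Assume $\lambda=1$ and $m\ge1$. Let $\mathbf f=(f_1,\dots,f_m)$ consist of orthonormal eigenfunctions with eigenvalues in $(\frac14,1]$.

**Step 1: a semigroup majorant.** Put
$$w=1+\int_0^\infty e^{-t}P_t|\mathbf f|^2\,dt.$$
Then $w$ is bounded, $\int w=m+1$, and $Lw=w-1-|\mathbf f|^2$. By (2.1),
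$$|\mathbf f|^2+|\nabla\mathbf f|^2\le e^{2t}P_t|\mathbf f|^2\qquad(t\ge\tfrac12),$$
and therefore, for all $t>0$,
$$\big|\nabla P_t|\mathbf f|^2\big|\le P_t(2|\mathbf f||\nabla\mathbf f|)\le e^2P_{t+1}|\mathbf f|^2.$$
Integrating in $t$ gives
$$|\mathbf f|^2+|\nabla\mathbf f|^2+|\nabla w|+|Lw|\le Cw.$$
Define $\Xi=(w^{-1/2}\mathbf f,\log w):X\to\mathbb R^{m+1}$ and $q=|\nabla\Xi|^2$. The chain rule yields
$$q\le C,\qquad|L\Xi|\le C,\qquad|\nabla\mathbf f|^2\le Cwq.\tag{7.1}$$

**Step 2: nondegeneracy.** The function $\chi=|\mathbf f|^2/w$ satisfies $|\nabla\chi|\le2\sqrt{\chi q}$. Test the equation for $f_i$ against $\chi f_i$ and sum over $i$:
$$\frac14\int\chi|\mathbf f|^2\le\int\Big(\chi|\nabla\mathbf f|^2+|\mathbf f||\nabla\mathbf f||\nabla\chi|\Big)\le C\int q|\mathbf f|^2.$$
By Cauchy–Schwarz, $\int\chi|\mathbf f|^2\ge m^2/\int w\ge m/2$. Hence
$$\int q|\mathbf f|^2\ge m/C.\tag{7.2}$$

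**Step 3: non-concentration.** For $v\in\operatorname{span}(f_i)$, $z\in\mathbb R^{m+1}$ and $\varepsilon>0$, we claim that
$$\int v^2q\,e^{-|\Xi-z|^2/\varepsilon^2}\le C\varepsilon\|v\|_2^2.\tag{7.3}$$
The map $b(\zeta)=\zeta/\sqrt{\varepsilon^2+|\zeta|^2}$ satisfies $|b|\le1$. Its Jacobian matrix is symmetric, with least eigenvalue
$$\varepsilon^2(\varepsilon^2+|\zeta|^2)^{-3/2}\ge(C\varepsilon)^{-1}e^{-|\zeta|^2/\varepsilon^2}.$$
Integrate $v^2\,b(\Xi-z)\cdot L\Xi$ by parts. This bounds the left side of (7.3) by
$$C\varepsilon\int\big(v^2|L\Xi|+2|v||\nabla v|\sqrt q\big).$$
Now use (7.1) and $\|\nabla v\|_2\le\|v\|_2$.

**Step 4: counting.** Let $\varepsilon\le1$, let $\xi$ be a standard Gaussian vector in $\mathbb R^{m+1}$, and put $u_j=f_j\,e^{\mathrm i\,\xi\cdot\Xi/\varepsilon}$. Then
$$\mathbb E\sum_j\|\nabla u_j\|_2^2=\int\big(|\nabla\mathbf f|^2+\varepsilon^{-2}q|\mathbf f|^2\big)\le Cm\varepsilon^{-2}.$$
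The positive operator $Th=\mathbb E\sum_j\langle h,\sqrt q\,u_j\rangle\sqrt q\,u_j$ on complex $L^2$ has kernel
$$\sqrt{q(x)q(y)}\;\mathbf f(x)\cdot\mathbf f(y)\;e^{-|\Xi(x)-\Xi(y)|^2/(2\varepsilon^2)}.$$
By (7.2), $\operatorname{tr}T\ge m/C$. Applying (7.3) with $v=\mathbf f(x)\cdot\mathbf f$ and $z=\Xi(x)$, and integrating in $x$, gives $\|T\|_{HS}^2\le C\varepsilon m$.

Let $W$ be the span of the eigenfunctions with eigenvalue below $\Lambda$. Let $\Pi$ be the orthogonal projection onto $\sqrt q\,W$; it has rank at most $\mathcal N(\Lambda)$. Since $q\le C$,
$$\|(1-\Pi)\sqrt q\,u_j\|_2^2\le C\operatorname{dist}(u_j,W)^2\le C\Lambda^{-1}\|\nabla u_j\|_2^2.$$
Consequently
$$\frac mC\le\operatorname{tr}(\Pi T)+\operatorname{tr}((1-\Pi)T)\le\sqrt{C\varepsilon m\,\mathcal N(\Lambda)}+\frac{Cm}{\varepsilon^2\Lambda}.$$
Choose $\varepsilon=C_0\Lambda^{-1/2}\le1$, with $C_0$ so large that the last term is at most half the left side. Then $m\le C\Lambda^{-1/2}\mathcal N(\Lambda)$. ∎

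## 8. Proof of Corollary 4

On closed weighted manifolds, $h_k\le C\sqrt{\lambda_{2k}\log(1+k)}$ with $C$ absolute, by [LOT] and [M] (see [L, §4.1]). Theorem 3 then gives the upper bound.

For the lower bound, let $S_0,\dots,S_k$ be disjoint sets of positive measure with $\mu^+(S_i)\le h\,\mu(S_i)$. We use the pseudo-Poincaré inequality
$$\|u-P_tu\|_1\le\sqrt{2t}\,\|\nabla u\|_1$$
from [BSW, proof of Theorem 2.3]. Applied to Lipschitz approximations of $\mathbf 1_{S_i}$, it gives
$$\langle\mathbf 1_{S_i}-P_t\mathbf 1_{S_i},\mathbf 1_{S_i}\rangle=\tfrac12\|\mathbf 1_{S_i}-P_t\mathbf 1_{S_i}\|_1\le\sqrt{t/2}\;h\,\mu(S_i).$$

Take $t=1/(8h^2)$, and let $\Pi$ be the spectral projection of $-L$ on $[0,8h^2]$. The orthonormal functions $e_i=\mathbf 1_{S_i}/\sqrt{\mu(S_i)}$ satisfy $(1-e^{-1})\|(1-\Pi)e_i\|_2^2\le\frac14$. Hence
$$\operatorname{rank}\Pi\ge\sum_i\|\Pi e_i\|_2^2>\frac{k+1}2,$$
so $\lambda_{\lceil k/2\rceil}\le8h^2$. By Theorem 3, $\lambda_k\le Ch^2$. ∎
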